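# Persistently damped waves on Anosov surfaces: the sharp decay rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave equation with a damping $a(t,x)\ge0$, smooth in $x$ and only measurable in $t$, on a closed surface with Anosov geodesic flow or on certain hyperbolic manifolds of higher dimension. Regular solutions decay uniformly if and only if the total mass of $a$ is persistently exciting. No geometric control is needed, and the damped region may move arbitrarily. The energy then decays like $\exp(-\gamma t^{2/5})$, and the exponent $2/5$ is optimal. If $a$ has a little regularity in time, the decay is exponential.

## 1 Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d=n+1\ge2$. We study the equation
$$\partial_t^2u-\Delta u+a(t,x)\,\partial_tu=0,\qquad t\ge0,\ x\in M,\tag{1.1}$$
and its energy $\mathcal E(t)=\frac12\int_M(|\partial_tu|^2+|\nabla u|^2)$. The damping may be switched on and off, and may move across $M$. Its activity is guaranteed only by an integral condition.

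**Definition 1.1.** Let $T,\mu>0$ and let $A=(A_k)_{k\ge0}$ be positive numbers. The class $\mathcal D(T,\mu,A)$ consists of the measurable functions $a:\mathbb R_+\times M\to\mathbb R_+$ such that, for all $t\ge0$ and $k\ge0$,
$$\|a(t,\cdot)\|_{C^k}\le A_k,\tag{1.2}$$
$$\int_t^{t+T}\!\!\int_M a\ge\mu.\tag{1.3}$$

The basic example is $a=\alpha(t)b(x)$, where $b\ge0$ is smooth and nonzero and $\alpha$ is a persistently exciting signal. This means that $\alpha$ lies in some class $\mathcal G(T,\mu)$ of $[0,1]$-valued functions with $\int_t^{t+T}\alpha\ge\mu$ for all $t$.

In infinite dimension, persistent excitation does not in general give stability, because a wave can cross the damped region while the signal is off [16]. Chitour, Mazanti and Sigalotti [8] found a model where it does. For transport on a network of circles with a mixing junction and two incommensurable lengths, they proved exponential stability uniformly over $\mathcal G(T,\mu)$. In their model every solution spreads over the network, so no signal can avoid it.

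For waves with time-dependent damping, the known uniform decay results [16, 20, 22] rest on versions of the geometric control condition [3], which asks every ray to meet the active damping. Without that condition, Jin [18] and Dyatlov, Jin and Nonnenmacher [12] proved exponential decay of regular solutions on hyperbolic and Anosov surfaces, for dampings that do not depend on time.

We show that chaos of the geodesic flow can play the role that incommensurability plays in [8].

**Hypothesis 1.2.** Either $M$ is a surface with Anosov geodesic flow, or $M$ has curvature $-1$ and every horocycle is dense in $S^*M$.

**Theorem 1.3.** *Assume Hypothesis 1.2. Given $T,\mu,A$ and $\sigma>0$, there are $C,\gamma>0$ such that, for every $a\in\mathcal D(T,\mu,A)$, the solutions of (1.1) satisfy*
$$\mathcal E(s+t)\le Ce^{-\gamma t^{2/5}}\|(u,\partial_tu)(s)\|^2_{H^{1+\sigma}\times H^\sigma},\qquad s,t\ge0.\tag{1.4}$$
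*Conversely, let $a\ge0$ satisfy (1.2). If (1.4) holds with $Ce^{-\gamma t^{2/5}}$ replaced by any function of $t$ tending to $0$, then (1.3) holds for some $T,\mu>0$.*

The rate cannot be improved. The next result does not need Hypothesis 1.2.

**Theorem 1.4.**

**i.** *Let $b\ge0$ be smooth, and suppose that some complete geodesic stays at positive distance from $\operatorname{supp}b$. There is $\alpha:\mathbb R_+\to\{0,1\}$ such that, for every $\sigma>0$, equation (1.1) with $a=b(x)+\alpha(t)$ has a solution with data in $H^{1+\sigma}\times H^\sigma$ and*
$$\limsup_{t\to\infty}\ t^{-2/5}\log\mathcal E(t)>-\infty.$$

**ii.** *There are a smooth nonzero $b\ge0$ and $T\ge\mu>0$ such that, for every $\sigma>0$, estimate (1.4) with $t$ in place of $t^{2/5}$ fails to hold uniformly over the dampings $\alpha(t)b(x)$ with $\alpha\in\mathcal G(T,\mu)$ valued in $\{0,1\}$.*

On an Anosov surface, a nonzero $b$ as in item i gives exponential decay by itself [12]. Adding a nonnegative damping can therefore destroy exponential decay. This requires arbitrarily fast switching.

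**Theorem 1.5.** *In Theorem 1.3, restrict to the dampings that satisfy, for some fixed $B,\kappa>0$,*
$$\int_s^{s+1}\|a(t+\delta,\cdot)-a(t,\cdot)\|_{L^\infty}\,dt\le B\delta^\kappa,\qquad s\ge0,\ 0<\delta<1.\tag{1.5}$$
*Then (1.4) holds with $e^{-\gamma t}$ in place of $e^{-\gamma t^{2/5}}$.*

Condition (1.5) covers on-off signals with a dwell time, as well as dampings that are Hölder continuous in time.

The exponent has the following explanation. A signal oscillating at twice the frequency of a wave partly reverses that wave in time; see [2, 14] for related resonance effects. Pulses of relative width $\delta$, placed where a standing wave has zero velocity, dissipate at rate $\delta^3$. They also turn propagation along a geodesic into diffusion with coefficient $1/\delta$. A wave of frequency $\lambda$ can travel a distance $\ell\approx\log\lambda$ before hyperbolicity disperses it. It can thus be held in place at the rate $\min_\delta(\delta^3+\delta^{-1}\ell^{-2})\approx\ell^{-3/2}$. Balancing $e^{-t\ell^{-3/2}}$ against the Sobolev weight $e^{-\sigma\ell}$ gives $t^{2/5}$.

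The upper bound has two parts. The first extends the key estimate of [12] to holes that change with time. It follows [11, 12, 18] in applying the fractal uncertainty principle [5, 9] to long products of operators, and uses a long-time WKB formula as in [1, 23]. We apply the uncertainty principle in small phase-space boxes, which avoids the local Ehrenfest times of [12]. The second part controls the time reversal, by comparing (1.1) with an equation damped by the *square* of a short time average of $a$. It uses a cubic dissipation bound of the kind found in [17], and the compactness–uniqueness method of [3].

Section 2 collects preliminaries and discusses the hypotheses. Section 3 treats the damped half-wave equation. Theorems 1.3 and 1.5 are proved in Section 4, and Theorem 1.4 in Section 5. Two technical lemmas are in the appendices.

## 2 Notation and preliminary facts

Constants $c,C>0$ may change from line to line. They are uniform over the class of dampings and over the small parameter $h$. Unmarked norms are $L^2$ norms or operator norms on $L^2$.

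Put $\Lambda=\sqrt{-\Delta}$ and $U(t)=e^{-it\Lambda}$. Let $\varphi^t$ be the Hamiltonian flow of $p=|\xi|$, and let $\operatorname{Op}$ be a semiclassical quantization [27].

Fix a real $\psi\in C_c^\infty((\frac12,2))$ with $\sum_{h\in2^{\mathbb Z}}\psi(h\lambda)^2=1$ for $\lambda>0$, and put $P_h=\psi(h\Lambda)$. Fix $\psi_1\in C_c^\infty((\frac14,4);[0,1])$ equal to $1$ on $[\frac12,2]$. For a function $f$ on $M$ we use the standard bounds $\|[\Lambda,f]\|\le C\|f\|_{C^k}$, for a fixed $k$, and $\|[P_h,f]\|\le Ch^\kappa\|f\|_{C^{0,\kappa}}$, for $0<\kappa\le1$.

### 2.1 The Cauchy problem

In the variable $z=(z_1,z_2)=(\Lambda u,\partial_tu)$, equation (1.1) reads
$$\dot z=\mathcal Az-a\Pi z,\qquad \mathcal A=J\Lambda,\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \Pi=\begin{pmatrix}0&0\\0&1\end{pmatrix}.\tag{2.1}$$
We allow complex solutions. Let $\|\cdot\|_\sigma$ be the norm of $H^\sigma(M;\mathbb C^2)$. The data of (1.1) correspond to the invariant subspace $X^\sigma$ defined by $\int_Mz_1=0$.

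Equation (2.1) is a bounded perturbation of a unitary group. It therefore has an invertible propagator $S(t,s)$ on every $H^\sigma$, and
$$\|z(s)\|^2-\|z(t)\|^2=2D(s,t),\qquad D(s,t):=\int_s^t\!\!\int_Ma|z_2|^2.\tag{2.2}$$
Commuting (2.1) with $\Lambda$ and interpolating gives
$$\|S(t,s)\|_{H^\sigma\to H^\sigma}\le C(1+t-s),\qquad 0\le\sigma\le1,\ t\ge s.\tag{2.3}$$

### 2.2 Dynamics and uncertainty

A horocycle is a straight line in a stable or unstable horosphere, lifted to $S^*M$. On a surface we use this word for the strong stable and unstable curves. Under Hypothesis 1.2 we use the following classical facts; see [12, §2.1] for surfaces.

**(G1)** The tangent bundle of $T^*M\setminus0$ splits as $E_s\oplus E_u\oplus E_0\oplus\mathbb R\,\xi\partial_\xi$, where $E_0$ is the flow direction. The bundles $E_s,E_u$ are isotropic, symplectically orthogonal to the last two summands, and Hölder continuous with some exponent $\theta\in(0,1]$. The flow has a local product structure and bounded distortion along horocycles.

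**(G2)** For each $\varepsilon>0$, all sufficiently long horocycle arcs meet every ball of radius $\varepsilon$ in $S^*M$. This follows by compactness from the density of horocycles, which on surfaces is the minimality of the strong foliations [24].

**(G3)** There are no conjugate points. Fix $r_1>0$, and let $\varrho=\operatorname{dist}(\cdot,o)$ on the universal cover $\widetilde M$. On $\{\varrho\ge r_1\}$, uniformly in $o$, all derivatives of $d\varrho$ are bounded, and the tangent space to the graph of $d\varrho$ is within $Ce^{-c\varrho}$ of $E_0\oplus E_u$. The map $G_t$ that moves points a distance $t$ towards $o$ satisfies $\|dG_t\|\le C_0$ on $\{\varrho\ge r_1+t\}$, with $C_0\ge1$ independent of $t$. These facts follow from the transversality of the vertical bundle to the weak stable and unstable bundles [21], and from the inclination lemma [23, §5].

A set $Z\subset\mathbb R^n$ is *$\nu$-porous from scale $R_0$ to $R_1$* if every segment of length $R\in(R_0,R_1)$ contains the centre of a ball of radius $\nu R$ disjoint from $Z$.

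**Theorem 2.1** (Bourgain–Dyatlov [5] for $n=1$; Cohen [9, Theorem 1.1]). *If $X,Y\subset[-1,1]^n$ are $\nu$-porous from scale $\hbar$ to $1$, then $\|\mathbf 1_X(x)\mathbf 1_Y(\hbar D_x)\|\le C\hbar^{\beta_1}$, where $C,\beta_1>0$ depend only on $\nu$ and $n$.*

### 2.3 On the hypotheses

Hypothesis 1.2 holds for all negatively curved surfaces. By Ratner's theory, it also holds for closed hyperbolic 3-manifolds with no immersed closed totally geodesic surface; see [19].

Some hypothesis on $M$ is needed. On a flat torus, take $u=f(x_1-t)$ with $f$ a narrow periodic bump, and take $b$ supported in a small ball. A periodic signal that is off whenever the supports meet leaves $u$ undamped. The loss $\sigma>0$ is also needed, since $\sigma=0$ forces geometric control for time-independent dampings.

We do not treat general Anosov manifolds of dimension at least three. For the subclass of products $\alpha(t)b(x)$, Theorem 1.4 excludes a uniform exponential rate but does not identify the best exponent.

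*Proof of the converse in Theorem 1.3.* Let $v=\operatorname{vol}M$, and let $u$ have data $(0,1)$ at time $s$. By assumption there is $T$, independent of $s$, with $\mathcal E(s+T)\le v/8$. The energy of $w=u-(t-s)$ vanishes at time $s$, and its derivative is
$$-\int_M a\,(w_t^2+w_t)\le\frac14\int_Ma.$$
The function $t-s$ has energy $v/2$. The triangle inequality gives $\sqrt{v/8}\ge\sqrt{v/2}-\frac12(\int_s^{s+T}\!\int_M a)^{1/2}$. This is (1.3) with $\mu=v/2$. ∎

## 3 The damped half-wave equation

Hypothesis 1.2 is in force in Sections 3 and 4.

**Proposition 3.1.** *Given $T,\mu,A$, there are $K,\beta,C>0$ such that, for every $q\in\mathcal D(T,\mu,A)$, the propagator $W$ of $\dot w=\pm i\Lambda w-qw$ satisfies*
$$\|W(s+t,s)P_h\|\le Ch^\beta\qquad\text{for }s\ge0,\ t\ge K\log(1/h).$$

### 3.1 Reduction to products with holes

Let $K_0$ be a large constant depending only on $M$. Let $L\ge T$ be a large constant, fixed in Lemma 3.3. Put $N=\lceil K_0\log(1/h)/L\rceil$.

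**Lemma 3.2.** *Let $r_0>0$. Let $b_0,\dots,b_{2N-1}$ be real symbols in a fixed bounded subset of $C_c^\infty(\{\frac14\le p\le4\})$, with $|b_j|\le1$. Suppose that $b_j$ vanishes on the cone over an open ball $O_j\subset S^*M$ of radius $r_0$. Then, for some $\beta_0>0$,*
$$\|U(L)\operatorname{Op}(b_{2N-1})\cdots U(L)\operatorname{Op}(b_0)\|\le Ch^{\beta_0}.$$

*Proof of Proposition 3.1.* By conjugation and translation, take the sign $-$ and $s=0$. Since $W$ is a contraction, it suffices to take $t=2NL$. Put
$$Q_j=\int_0^Lq(jL+\tau,\cdot)\circ\varphi^\tau\,d\tau .$$
Egorov's theorem needs no regularity in time, and gives
$$W((j+1)L,jL)\,\psi_1(h\Lambda)=U(L)\operatorname{Op}(\psi_1(p)e^{-Q_j})+O(h).$$

The Liouville measure is invariant, so the mean of $Q_j$ over $S^*M$ is at least $2c_1:=\mu/\operatorname{vol}M$. The $Q_j$ are uniformly Lipschitz. Hence $Q_j\ge c_1$ on a ball of radius $2r_0$, for a small uniform $r_0$. Let $\chi_j$ be a homogeneous cutoff with values in $[0,1]$, supported over this ball and equal to $1$ over the concentric ball of radius $r_0$.

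For $\zeta\in\mathbb C$, define the product, ordered as in Lemma 3.2,
$$F(\zeta)=\prod_{j=0}^{2N-1}U(L)\operatorname{Op}\big(\psi_1(p)e^{-Q_j}(1-\chi_j+\zeta\chi_j)\big).$$
Each step of $W$ commutes with $P_h$ up to $O(h)$. Therefore $W(2NL,0)P_h=F(1)P_h+O(N^2h)$.

For $|\zeta|=e^{c_1}$, all symbols have modulus at most $1$. Thus $\|F(\zeta)\|\le(1+Ch^{1/2})^{2N}\le C$.

For $|\zeta|=\varepsilon$, expand the product. Both $\chi_j$ and $1-\chi_j$ vanish over a ball of radius $r_0$, so Lemma 3.2 applies to every term. Thus $\|F(\zeta)\|\le C(1+\varepsilon)^{2N}h^{\beta_0}\le Ch^{\beta_0/2}$ if $\varepsilon$ is small.

Hadamard's three-circles theorem now gives $\|F(1)\|\le Ch^\beta$. ∎

### 3.2 An explicit formula for the products

Write the product in Lemma 3.2 as $V_-V_+$, where $V_+$ contains $b_0,\dots,b_{N-1}$. Let $\mathcal K_+$ be the conic set of $\rho$ such that $\varphi^{-kL}\rho$ does not lie over $O_{N-k}$ for any $1\le k\le N$.

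An *unstable state* is a function $v=e^{i\Phi/h}g$, supported in a small ball, with the following properties:

- $\Phi$ is real, has uniformly bounded derivatives, and satisfies $\frac18\le|d\Phi|\le8$.
- $|\partial^\alpha g|\le C_\alpha h^{-|\alpha|/4}$.
- For $x\in\operatorname{supp}g$, the point $(x,d\Phi(x))$ lies in $\mathcal K_+$, and the tangent space to the graph of $d\Phi$ at this point is within $Ch$ of $E_0\oplus E_u$.

**Lemma 3.3.** *If $L$ is large, then for every $m$ one can write*
$$V_+f=\int v_\omega\,d\nu_f(\omega)+O(h^m\|f\|),$$
*where the $v_\omega$ are unstable states and the measure $\nu_f$ has total variation $O(h^{-C_1}\|f\|)$. The exponent $C_1$ does not depend on $m$.*

*Proof.* **Step 1: initial states.** Up to $O(h^\infty)$, we may replace $f$ by $\psi_2(h\Lambda)f$, where $\psi_2\in C_c^\infty((\frac18,8))$ equals $1$ near $[\frac14,4]$.

By [26, Lemma 5.1.3], there is a Schwartz function $\chi$ with $\int|\chi|^2=1$ such that $\chi(\Lambda-\lambda)$ has kernel
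$$\lambda^{n/2}e^{i\lambda\operatorname{dist}(x,o)}g(x,o,\lambda)+O(\lambda^{-\infty}).$$
Here $g$ has bounded derivatives and is supported where $r_1\le\operatorname{dist}(x,o)\le r_2$, with $r_2$ below the injectivity radius.

Insert the identity $\int\chi(\Lambda-\lambda)\bar\chi(\Lambda-\lambda)\,d\lambda=1$. Only $h\lambda\in[\frac18,8]$ contributes, up to $O(h^\infty)$. It therefore suffices to propagate functions $\Sigma(e^{i\lambda\varrho}g_0)$. Here $\varrho=\operatorname{dist}(\cdot,o)$ on $\widetilde M$, the amplitude $g_0$ is bounded in $C_c^\infty(\{r_1\le\varrho\le r_2\})$, and $\Sigma$ denotes summation over deck transformations.

**Step 2: one factor.** The WKB method in bounded time gives, for $g\in C_c^\infty(\{\varrho\ge r_1\})$,
$$U(L)\operatorname{Op}(b_j)\,\Sigma(e^{i\lambda\varrho}g)=e^{-i\lambda L}\,\Sigma\Big(e^{i\lambda\varrho}\sum_{k<m}h^k(D_{j,k}g)\circ G_L\Big)+O\big(h^{m-C}\mathsf v\,\|g\|_{C^{2m+C}}\big).$$
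Here $\mathsf v$ is the number of unit balls needed to cover $\operatorname{supp}g$, and $C$ in the exponents depends only on $d$.

Each $D_{j,k}$ is a differential operator of order at most $2k$. By (G3), its coefficients have uniformly bounded derivatives. They vanish unless $(x,h\lambda\,d\varrho(x))\in\operatorname{supp}b_j$. The leading term is $(b_jg)\circ G_L\cdot|\det dG_L|^{1/2}$, with $b_j$ evaluated on the graph of $h\lambda\,d\varrho$.

**Step 3: iteration.** Put $g_0^0=g_0$ and $g_0^k=0$ for $k>0$, and define
$$g_{j+1}^k=\sum_{i\le k}(D_{j,i}\,g_j^{k-i})\circ G_L .$$
Let $x_j^{k,l}=\sup|\nabla^lg_j^k|$. Then $x_{j+1}^{k,l}$ is at most $C_0^{l+d/2}x_j^{k,l}$ plus a fixed linear combination of the $x_j^{k',l'}$ with
$$k'\le k,\qquad l'+2k'\le l+2k,\qquad (k',l')\ne(k,l).$$
Put $\Theta=2C_0^d$. Induction on $(k,l)$ in lexicographic order gives
$$x_j^{k,l}\le C_{k,l}\,\Theta^{j(1+l+2k)}.$$

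The constant $\Theta$ does not depend on $L$. We fix $L$ so large that $\Theta^N\le Ch^{-1/4}$. Then $g=\sum_{k<m}h^kg_N^k$ satisfies $\|g\|_{C^l}\le C_lh^{-(1+l)/4}$. Since $\mathsf v\le h^{-C}$ at every step, the accumulated remainder is $O(h^{m/2-C})$, and $m$ is arbitrary.

On $\operatorname{supp}g$ we have $(x,h\lambda\,d\varrho(x))\in\mathcal K_+$ and $\varrho\ge K_0\log(1/h)$. For large $K_0$, (G3) gives the condition on tangent spaces. A partition of unity cuts $h^{1/4}e^{i\lambda\varrho}g$ into $O(h^{-C})$ unstable states. ∎

By Egorov's theorem, $V_-^*$ equals
$$U(-L)\operatorname{Op}(b_N\circ\varphi^{-L})\cdots U(-L)\operatorname{Op}(b_{2N-1}\circ\varphi^{-L})$$
up to $O(Nh)$. We replace $V_-^*$ by this product. Complex conjugation reverses time, so Lemma 3.3 applies to it with *stable states*. These are defined with $E_s$ in place of $E_u$, and with the set $\mathcal K_-$ of points whose forward orbits avoid the corresponding holes.

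### 3.3 Proof of Lemma 3.2

Put
$$r=h^{1/(2+\theta)},\qquad \hbar=h/r^2=r^\theta .$$
Using a finite partition of unity $\sum\vartheta_i^2=1$, we work in a chart. We absorb $\vartheta_i$ and the volume density into the amplitudes.

Choose a real $\chi\in C_c^\infty(\mathbb R^d)$ with $\sum_{k\in\mathbb Z^d}\chi(\cdot-k)^2=1$. For $\rho_0=(x_0,\xi_0)\in r\mathbb Z^{2d}$, put
$$Q_{\rho_0}=\chi\Big(\frac{hD-\xi_0}r\Big)\chi\Big(\frac{x-x_0}r\Big).$$
Then $\sum Q_{\rho_0}^*Q_{\rho_0}=1$. By nonstationary phase, only the $O(r^{-2d})$ boxes with $\frac1{10}\le p(\rho_0)\le10$ matter.

Fix such a box. Take an orthonormal basis of $E_s(\rho_0)$ and the symplectically dual basis of $E_u(\rho_0)$. Let $y_+(\rho)$ and $y_-(\rho)$ be the coordinates of $\rho-\rho_0$ in these two bases, with respect to the splitting (G1) at $\rho_0$. They are affine maps into $\mathbb R^n$. By (G1), their quantizations satisfy the canonical commutation relations. A metaplectic operator therefore conjugates $(\hat y_-,\hat y_+)$ to $(x',\pm hD_{x'})$, with $x'\in\mathbb R^n$.

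Let $C_2$ be a large constant. Lemma A.1 provides sets $Z_\pm\subset B(0,Cr)$, $\nu$-porous from scale $h$ to $1$, such that
$$\rho\in\mathcal K_\pm,\ \ |\rho-\rho_0|\le C_2r\quad\Longrightarrow\quad\operatorname{dist}(y_\pm(\rho),Z_\pm)\le Ch/r.\tag{3.1}$$
Let $\varepsilon>0$ and $\delta=h^{1-\varepsilon}/r$. Let $\mathsf P_\pm$ be the spectral projector of $\hat y_\pm$ onto the $\delta$-neighbourhood of $Z_\pm$.

**Step 1: the projectors are almost orthogonal.** Rescale by $Cr$, so that the semiclassical parameter becomes comparable to $\hbar$. The $c\hbar$-neighbourhoods of the rescaled sets are still porous. The rescaled $\delta$-neighbourhoods are covered by $O(h^{-n\varepsilon})$ translates of them. Translations do not change the norm in Theorem 2.1. Hence, for a small fixed $\varepsilon$,
$$\|\mathsf P_-\mathsf P_+\|\le Ch^{-2n\varepsilon}\hbar^{\beta_1}\le Ch^{\beta_0}.\tag{3.2}$$

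**Step 2: localization of the states.** We claim that $(1-\mathsf P_+)Q_{\rho_0}v=O(h^\infty)$ for every unstable state $v=e^{i\Phi/h}g$.

Put $\tilde g=\chi((x-x_0)/r)\,g$. Since $r\le h^{1/4}$, we have $|\partial^\alpha\tilde g|\le C_\alpha r^{-|\alpha|}$.

Suppose first that $|d\Phi-\xi_0|\ge C_2r/2$ on $\operatorname{supp}\tilde g$. Then each integration by parts gains $h/r^2$, and $Q_{\rho_0}v=O(h^\infty)$.

Otherwise there is $x_1\in\operatorname{supp}\tilde g$ such that $\rho_1=(x_1,d\Phi(x_1))\in\mathcal K_+$ lies within $C_2r$ of $\rho_0$. Put $\eta=y_+(\rho_1)$. For each component $i$,
$$e^{-i\Phi/h}(\hat y_+^i-\eta^i)e^{i\Phi/h}=F(x)+e\cdot hD,\qquad F(x)=y_+^i(x,d\Phi(x))-\eta^i,$$
where $e$ is a bounded constant vector.

The differential of $y_+$ vanishes on $(E_0\oplus E_u)(\rho_0)$. The tangent space to the graph at $\rho_1$ is within $Cr^\theta$ of this space. So $|\nabla F|\le Cr^\theta$ and $|F|\le Cr^{1+\theta}$ for $|x-x_0|\le Cr$. The higher derivatives of $F$ are bounded. Since $r^{1+\theta}=h/r$ and $r^3\le h$, we obtain
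$$|\partial^\alpha F|\le C_\alpha(h/r)\,r^{-|\alpha|}\qquad\text{for all }\alpha.$$

Thus each application of $F+e\cdot hD$ to $\tilde g$ gains a factor $h/r$. So does each commutator of $\hat y^i_+$ with the frequency cutoff in $Q_{\rho_0}$. It follows that
$$\|(\hat y_+^i-\eta^i)^kQ_{\rho_0}v\|\le C_k(h/r)^k\qquad\text{for all }k.$$
The part of $Q_{\rho_0}v$ with $|\hat y_+-\eta|>\delta/2$ is therefore $O(h^{k\varepsilon})$ for all $k$. With (3.1), this proves the claim. The same holds for $\mathsf P_-$ and stable states.

**Step 3: summation.** Let $\|f\|=\|f'\|=1$. Apply Lemma 3.3 with a large $m$, then Step 2 and (3.2). Summing over charts and boxes,
$$|\langle V_+f,V_-^*f'\rangle|\le Ch^{\beta_0}\sum_{i,\rho_0}\|Q_{\rho_0}\vartheta_iV_+f\|\,\|Q_{\rho_0}\vartheta_iV_-^*f'\|+O(h).$$
By Cauchy–Schwarz, the sum is at most $\|V_+f\|\,\|V_-^*f'\|\le C$. ∎

## 4 Proof of the decay estimates

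### 4.1 High frequencies

Put $\ell_h=K\log(1/h)$, where $K$ is large enough for Proposition 3.1 to apply to the auxiliary dampings used below.

**Proposition 4.1.** *For $a\in\mathcal D(T,\mu,A)$ and small $h$, the solutions of (2.1) satisfy*
$$\|P_hz(s)\|^2\le C\ell_h^{1/2}\int_s^{s+\ell_h}\|P_h(\sqrt a\,z_2)\|^2\,dt+Ch^c\|z(s)\|^2.\tag{4.1}$$

*Proof.* Take $s=0$ and $\|z(0)\|=1$. Write $\ell=\ell_h$ and $y=P_hz$, so that
$$\dot y=\mathcal Ay-a\Pi y+O(h).$$
Double integrals are over $(0,\ell)\times M$. Put $D_h=\iint a|y_2|^2$.

Divide $\mathbb R_+$ into intervals $I$ of equal length $\tau\asymp h^{1/2}$, with $\ell/\tau$ an integer. Let $\bar a(t,x)$ be the average of $a(\cdot,x)$ over the interval containing $t$.

**Step 1: a cubic lower bound for the dissipation.** We show that
$$\iint\bar a^3|y|^2\le CD_h+Ch^c.\tag{4.2}$$

Let $0\le\alpha\le A_0$ have mean $\bar\alpha$ on $I$, and let $\lambda\tau\ge1$. The subset of $I$ where $|\cos(\lambda t+\phi)|<\varepsilon$ has measure at most $C\varepsilon\tau$. Taking $\varepsilon=c\bar\alpha$ gives
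$$\int_I\alpha\cos^2(\lambda t+\phi)\,dt\ge c\tau\bar\alpha^3.$$
Let $t_0$ be the left end of $I$. Expanding in eigenfunctions, we get, for every $g$ with spectrum in $\{\Lambda\ge1/(4h)\}$,
$$\int_I\alpha(t)\,\|\Pi e^{(t-t_0)\mathcal A}g\|^2dt\ge c\tau\bar\alpha^3\|g\|^2.\tag{4.3}$$

Take a partition of unity $\sum\chi_k^2=1$ adapted to balls of radius $h^{c'}$ with centres $x_k$. Put $g_k=\psi_1(h\Lambda)\chi_ky(t_0)$. By the commutator bounds,
$$\chi_ky(t)=e^{(t-t_0)\mathcal A}g_k+O(\tau h^{-Cc'})\qquad\text{on }I.$$
For small $c'$, these errors sum over $k$ to $O(h^{1/4})$. Moreover $a(t,x)=a(t,x_k)+O(h^{c'})$ on $\operatorname{supp}\chi_k$.

Apply (4.3) with $\alpha=a(\cdot,x_k)$ and $g=g_k$, and sum over $k$. This gives
$$\int_I\!\int_Ma|y_2|^2\ge c\int_I\!\int_M\bar a^3|y|^2-C\tau h^c.$$
Summing over $I$ proves (4.2).

**Step 2: comparison.** Put $q=\bar a^2$. By Cauchy–Schwarz, $q$ belongs to a class $\mathcal D(T',\mu',A')$ independent of $h$. Let $W$ be the propagator of $\mathcal A-q$, where $q$ acts on both components. Diagonalizing $J$ gives two half-wave equations, so $\|W(\ell,0)P_h\|\le Ch^\beta$.

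Let $\phi(t)=W(\ell,t)^*\phi_\ell$ with $\|\phi_\ell\|=1$. Then $\|\phi(t)\|\le1$ and $\iint q|\phi|^2\le1$. Duhamel's formula gives
$$|\langle y(\ell),\phi_\ell\rangle|\le Ch^c+\Big(\iint q|y|^2\Big)^{1/2}+D_h^{1/2}\Big(\iint a|\phi|^2\Big)^{1/2}.\tag{4.4}$$

For the first integral, use $\bar a^2\le\frac1{4\ell}+2\ell^{1/2}\bar a^3$ and (4.2). Since $\|y(t)\|\le\|y(0)\|+C\ell h$, we obtain
$$\iint q|y|^2\le\tfrac14\|y(0)\|^2+C\ell^{1/2}D_h+Ch^c.$$

For the second, note that $\frac d{dt}\int_Mf|\phi|^2=O(\|f\|_{C^k})$ for every time-independent $f$. So we may freeze $|\phi|^2$ on each $I$, and
$$\iint a|\phi|^2\le\iint\bar a|\phi|^2+C\ell\tau\le\ell^{1/2}+C\ell\tau.$$

Now (4.4) gives $\|y(\ell)\|\le\frac12\|y(0)\|+C\ell^{1/4}D_h^{1/2}+Ch^c$. The energy identity gives $\|y(0)\|^2\le\|y(\ell)\|^2+2D_h+C\ell h$. Hence
$$\|y(0)\|^2\le C\ell^{1/2}D_h+Ch^c.$$
Finally, $\sqrt a$ is uniformly $\frac12$-Hölder in $x$, so $[P_h,\sqrt a]=O(h^{1/2})$. This proves (4.1). ∎

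### 4.2 Low frequencies

**Proposition 4.2.** *Let $a\in\mathcal D(T,\mu,A)$ and $z(t)=e^{t\mathcal A}z_0$ with $z_0\in X^0$. If $az_2=0$ almost everywhere on $\mathbb R_+\times M$, then $z_0=0$.*

*Proof.* Let $\mathcal N(a)$ be the closed space of such $z_0$. The corresponding waves also solve (2.1), so (4.1) gives $\|P_hz_0\|\le Ch^c\|z_0\|$. The unit ball of $\mathcal N(a)$ is thus compact, and $\mathcal N(a)$ is finite-dimensional.

By (1.2) and (1.3), there is $r>0$ with the following property. For each $j\ge1$, there is a ball $B_j$ of radius $r$ on which $a(t,\cdot)>0$ for a set of $t\in[jT,(j+1)T]$ of positive measure. So $z_2(t)=0$ on $B_j$ for a set of such times of positive measure.

Let $t_j$ be a non-isolated point of this set. Since $z_2\in C^1(\mathbb R;H^{-1})$, both $z_2(t_j)$ and $\partial_tz_2(t_j)$ vanish on $B_j$. By finite speed of propagation, $z_2=0$ on $(t_j-\frac r2,t_j+\frac r2)\times\frac12B_j$.

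Choose $\tilde a$ in some class $\mathcal D(T',\mu',A')$, supported in the union of the sets $(t_j-\frac r4,t_j+\frac r4)\times\frac12B_j$. For $\chi\in C_c^\infty((-\frac r4,\frac r4))$, put $z_\chi=\int\chi(t)z(t)\,dt$. All the vectors $\mathcal A^kz_\chi$ lie in the finite-dimensional space $\mathcal N(\tilde a)$.

If $z_\chi\ne0$, their span contains an eigenvector $w$ of $\mathcal A$. Then $w_2$ solves an eigenvalue equation for $\Delta$ and vanishes on a ball, so $w_2=0$. It follows that $\Lambda w_1=0$. Since $w\in X^0$, we get $w=0$, a contradiction. Thus $z_\chi=0$ for all $\chi$, and $z_0=0$. ∎

**Lemma 4.3.** *For every $\lambda_1>0$ there are $\ell_0,C>0$ such that all solutions in $X^0$ satisfy*
$$\|\mathbf 1_{\Lambda\le\lambda_1}z(s)\|^2\le\tfrac14\|z(s)\|^2+CD(s,s+\ell_0).$$

*Proof.* Suppose not. After translating in time, there are dampings $a^k$ in the class and solutions $z^k$ with
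$$\|z^k(0)\|=1,\qquad D^k(0,k)\le1/k,\qquad \|\mathbf 1_{\Lambda\le\lambda_1}z^k(0)\|^2\ge\tfrac14.$$
Along a subsequence, $a^k\to a$ weakly-$*$ in $L^\infty$, and $a$ belongs to the same class. By Arzelà–Ascoli we may also assume that $z^k\to z$ locally uniformly in time with values in $H^{-1}$. In particular $z(0)\ne0$.

Since $a^kz_2^k\to0$ in $L^2_{\rm loc}$, the limit $z$ is an undamped wave. The $a^k$ are uniformly smooth in $x$, so $a^kz_2^k\to az_2$ in distributions. Hence $az_2=0$, which contradicts Proposition 4.2. ∎

### 4.3 Proof of Theorem 1.3

We may assume $\sigma\le1$. Fix a dyadic $h_0$ so small that the last terms of (4.1), summed over dyadic $h\le h_0$, are at most $\frac14\|z(s)\|^2$.

Let $\ell$ be large. Sum (4.1) over dyadic $h\in[e^{-\ell/K},h_0]$. Use Lemma 4.3 for lower frequencies and the $H^\sigma$ norm for higher ones. This gives
$$\|z(s)\|^2\le C\ell^{1/2}D(s,s+\ell)+Ce^{-2\sigma\ell/K}\|z(s)\|_\sigma^2.$$
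By (2.2),
$$\|z(s+\ell)\|^2\le(1-c\ell^{-1/2})\|z(s)\|^2+Ce^{-2\sigma\ell/K}\|z(s)\|_\sigma^2.$$
Iterate this $\lfloor t/\ell\rfloor$ times and use (2.3):
$$\|z(s+t)\|^2\le\Big(e^{-c\ell^{-1/2}\lfloor t/\ell\rfloor}+C(1+t)^3e^{-2\sigma\ell/K}\Big)\|z(s)\|_\sigma^2.$$
The choice $\ell=t^{2/5}$ proves (1.4). ∎

### 4.4 Proof of Theorem 1.5

**Step 1: there is no time reversal.** We show that, for some $\beta>0$,
$$\|S(s+\ell_h,s)P_h\|\le Ch^\beta.\tag{4.5}$$

Take $s=0$ and $\ell=\ell_h$. Let $W$ be the propagator of $\mathcal A-a/2$. Put $y(t)=W(t,0)P_hz_0$ with $\|z_0\|=1$, and put $\Gamma=\operatorname{diag}(1,-1)$. Proposition 3.1 gives $\|y(\ell)\|\le Ch^\beta$. Duhamel's formula gives
$$S(\ell,0)P_hz_0-y(\ell)=\tfrac12\int_0^\ell S(\ell,t)\,a\Gamma y\,dt.$$

Let $\tau=h^{1/2}$ and $a_\tau(t)=\tau^{-1}\int_t^{t+\tau}a$. By (1.5), replacing $a$ by $a_\tau$ in the factor $a\Gamma y$ costs $O(\ell\tau^\kappa)$. Replacing $y$ by $\psi_1(h\Lambda)y$ costs $O(\ell^2h)$.

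Put $\mathsf N(t)=\frac12a_\tau\Gamma J\Lambda^{-1}\psi_1(h\Lambda)$. Then $\mathsf N=O(h)$ and $\dot{\mathsf N}=O(h/\tau)$. Since $\Gamma$ anticommutes with $J$,
$$[\mathcal A,\mathsf N]=a_\tau\Gamma\psi_1(h\Lambda)+O(h).$$
Therefore
$$S(\ell,t)\,a_\tau\Gamma\psi_1(h\Lambda)y=-\frac d{dt}\big(S(\ell,t)\mathsf Ny\big)+O(h/\tau).$$
Integrating proves (4.5).

**Step 2: summation over frequencies.** Assume $\sigma\le\frac12$. Let $F(t)$ be the supremum of $\|S(s+t,s)\|_{X^\sigma\to X^0}$ over $s$ and over the dampings considered.

Write $z=z_{\rm low}+\sum_{h\le h_0}P_h^2z$, with $\|z\|_\sigma=1$. After time $\ell_h$, the piece $P_h^2z$ has $L^2$ norm $O(h^{\sigma+\beta})$ by (4.5). Its $H^1$ norm is $O(\ell_hh^{\sigma-1})$ by (2.3). By interpolation, its $H^\sigma$ norm is $O(h^{\beta/4})$.

Similarly, (1.4) and (2.3) show that $z_{\rm low}$ has $H^\sigma$ norm at most $\frac14$ after some time $t_0=t_0(h_0)$. Hence, for $t\ge t_0$,
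$$F(t)\le\tfrac14F(t-t_0)+C\sum_{h\le h_0,\ \ell_h\le t}h^{\beta/4}F(t-\ell_h)+Ce^{-\sigma t/K}.$$

Choose $h_0$ with $C\sum_{h\le h_0}h^{\beta/8}\le\frac14$. Then choose $\gamma>0$ with $\gamma K\le\min(\beta/8,\sigma)$ and $e^{\gamma t_0}\le2$. The function $G(t)=\sup_{t'\le t}e^{\gamma t'}F(t')$ satisfies $G\le\frac34G+C$, so it is bounded. ∎

## 5 Optimality

For $\lambda>0$, put $\omega=\Lambda-\lambda$ and $R(\phi)=e^{\phi J}$. Thus $e^{t\mathcal A}=R(\lambda t)e^{tJ\omega}$, and
$$\Pi(\phi):=R(-\phi)\Pi R(\phi)=\begin{pmatrix}\sin^2\phi&-\sin\phi\cos\phi\\-\sin\phi\cos\phi&\cos^2\phi\end{pmatrix}.$$

### 5.1 Proof of Theorem 1.4.i

Let $\ell=c_0\log(1/h)$. Lemma B.1 with $r=\ell$ gives $\lambda\asymp1/h$ and a unit vector $f$ with $\|\omega f\|\le C/\ell$ and $bf=O(h^\infty)$.

Put $\delta=\ell^{-1/2}$. Let $\alpha_\delta$ be the indicator function of $\pi\mathbb Z+[-\delta,\delta]$, and take $a=b+\alpha_\delta(\lambda t)$. In the variable $w=R(-\lambda t)z$, equation (2.1) becomes
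$$\dot w=J\omega w-F(\lambda t)w,\qquad F(\phi)=(b+\alpha_\delta(\phi))\,\Pi(\phi).\tag{5.1}$$
The mean of $F$ is $\bar F=\operatorname{diag}(\frac b2+m_1,\frac b2+m_2)$, where $0<m_1\le\delta^3$ and $m_2\asymp\delta$.

**Step 1: a slow mode of the averaged equation.** We use a minimax argument of the type introduced for overdamped systems in [10]. For $0\le\nu\le m_2/2$, let $e(\nu)$ be the lowest eigenvalue of the quadratic form
$$g\longmapsto\int_M\frac{|\omega g|^2}{\frac b2+m_2-\nu}+\int_M\Big(\frac b2+m_1-\nu\Big)|g|^2,\qquad g\in H^1(M).$$
The function $e$ is continuous, and $e(0)\ge m_1>0$. Testing with $f$ gives
$$e(\nu)\le\frac C{\delta\ell^2}+\delta^3+O(h)-\nu .$$
This is negative at $\nu_1=C_3\ell^{-3/2}$ if $C_3$ is large, and $\nu_1\le m_2/2$ for small $h$. So $e(\nu)=0$ for some $\nu\in(0,\nu_1)$.

Let $Y_1$ be a corresponding eigenfunction, and put $Y_2=-(\frac b2+m_2-\nu)^{-1}\omega Y_1$. Normalize $Y=(Y_1,Y_2)$ so that $\|Y\|=1$. Then
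$$(J\omega-\bar F)Y=-\nu Y.$$
This equation gives $\|\omega Y\|\le C$ and, by iteration, $\|Y\|_\sigma\le C_\sigma\lambda^\sigma$.

**Step 2: return to the true equation.** Put $G(\phi)=\int_0^\phi(\bar F-F)$. It is periodic and has the form $G_0(\phi)+bG_1(\phi)$ with bounded matrices $G_0,G_1$. Since $[\Lambda,b]$ is bounded, $\|\omega GY\|\le C$. Therefore
$$e^{-\nu t}\big(Y+\lambda^{-1}G(\lambda t)Y\big)$$
solves (5.1) up to a source of size $O(1/\lambda)$.

The mean of $Y_1$ is $O(1/\lambda)$, because $\|\omega Y\|\le C$. Removing it gives $\tilde Y\in X^\sigma$ with
$$\|S(t,0)\tilde Y\|\ge e^{-\nu t}-C(1+t)/\lambda.$$
At the time $t_\lambda=\log\lambda/(2\nu_1)\asymp(\log\lambda)^{5/2}$, this is at least $\frac12\lambda^{-1/2}$.

**Step 3: a single signal.** Suppose that $\alpha$ has been defined on $[0,s_k)$, starting from $s_0=0$. Choose $\lambda$ as above with $\log\lambda\ge s_k+k$. Put $s_{k+1}=s_k+t_\lambda$, and set $\alpha(t)=\alpha_\delta(\lambda(t-s_k))$ on $[s_k,s_{k+1})$.

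The vector $S(s_k,0)^{-1}\tilde Y$ has $H^\sigma$ norm at most $C_\sigma e^{C_\sigma s_k}\lambda^\sigma$. Hence, for large $k$,
$$\|S(s_{k+1},0)\|_{X^\sigma\to X^0}\ge\lambda^{-C'_\sigma}\ge\exp\big(-C''_\sigma s_{k+1}^{2/5}\big).$$
The uniform boundedness principle gives $z_0\in X^\sigma$ for which $\exp(2C''_\sigma s_k^{2/5})\|S(s_k,0)z_0\|$ is unbounded. Its real or imaginary part is the required datum. ∎

### 5.2 Proof of Theorem 1.4.ii

Let $x(\cdot)$ be a closed geodesic of length $T$. Take small numbers $0<r\ll t_*$. Choose $0\le b\le1$ equal to $1$ near $x([-r,r])$ and equal to $0$ near $x(\pm t_*+[-2r,2r])$.

Let $f,\lambda$ be given by Lemma B.1 for this $r$. Let $\ell$ be the largest multiple of $T$ below $c_0\log(1/h)$. Put $v_0=(f,-if)/\sqrt2$, so that $e^{t\mathcal A}v_0=U(t)v_0$, and define $v_{j+1}=e^{\ell\mathcal A}\Gamma v_j$.

Since $\Gamma e^{t\mathcal A}=e^{-t\mathcal A}\Gamma$, the $v_j$ alternate between $v_0$ and $\Gamma U(-\ell)v_0$. In particular,
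$$\|v_j\|=1,\qquad\|\omega v_j\|\le C,\qquad (1-b)v_j=O(h^\infty).$$

Fix $0<\delta<t_*$, and define two signals $\alpha^\pm$ on $[0,\ell)$. On $[0,\delta]$, $\alpha^\pm$ is the indicator function of $\{\pm\cos2\lambda t>0\}$. On $(\delta,\ell)$, both equal the indicator function of $t_*+[0,r]+T\mathbb N$. Every concatenation of these blocks belongs to $\mathcal G(T,r)$. Let $S^\pm$ be the propagators over $[0,\ell]$ for the dampings $\alpha^\pm b$. Then $\|S^+-S^-\|\le\delta$.

The mean of $\operatorname{sgn}(\cos2\phi)\,\Pi(\phi)$ is $-\Gamma/\pi$. By Duhamel's formula, the difference of the two propagators over $[0,\delta]$ sends $v_j$ to
$$\frac\delta\pi\,e^{\delta\mathcal A}\Gamma v_j+O(\delta^2+h).$$
By Lemma B.1, the later pulses act on the wave $e^{t\mathcal A}\Gamma v_j$ only by $O(h^\infty)$. Hence
$$(S^+-S^-)v_j=\frac\delta\pi\,v_{j+1}+O(\delta^2+h).$$

Given $k$, choose $\delta$ small in terms of $k$. For small $h$ we then have $\|(S^+-S^-)^kv_0\|\ge\frac12(\delta/\pi)^k$. Expanding the power, one of the $2^k$ concatenations satisfies
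$$\|S(k\ell,0)v_0\|\ge c_k>0,$$
with $c_k$ independent of $h$.

A uniform exponential estimate would give $c_k\le Ce^{-\gamma k\ell/2}h^{-\sigma}$. If $\gamma kc_0>2\sigma$, this fails as $h\to0$. ∎

## Appendix A. Porosity

**Lemma A.1.** *If $K_0$ is large, there are sets $Z_\pm\subset B(0,Cr)$ that satisfy (3.1) and are $\nu$-porous from scale $h$ to $1$, with $\nu>0$ uniform.*

*Proof.* We treat the sign $+$, and identify a covector with its ray when measuring distances between orbits. Parametrize the strong stable leaf of $\rho_0$ by $\eta\mapsto\rho_\eta$, with $\eta\in\mathbb R^n$. Use arc length if $n=1$ and flat coordinates otherwise, normalized so that $y_+(\rho_\eta)=\eta+O(|\eta|^2)$. Put
$$Z_+=\{\eta:\ |\eta|\le Cr,\ \ \varphi^{-kL}\rho_\eta\notin\tfrac12O_{N-k}\ \text{ for }1\le k\le N\}.$$

Let $\rho\in\mathcal K_+$ with $|\rho-\rho_0|\le C_2r$. By the local product structure, $\rho$ is joined to some $\rho_\eta$, with $|\eta|\le Cr$, by a path of length $O(r)$. This path is first radial and then lies in a weak unstable leaf. Its unit tangent is within $O(r^\theta)$ of $\ker dy_+$. Therefore
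$$y_+(\rho)=\eta+O(r^{1+\theta})=\eta+O(h/r).$$
The backward orbits of $\rho$ and $\rho_\eta$ stay $O(r)$-close, so $\eta\in Z_+$ for small $h$. This proves (3.1).

Now let $I$ be a segment of length $R\in(h,1)$. Let $k\ge1$ be the first index for which the image of $I$ under $\eta\mapsto\varphi^{-kL}\rho_\eta$ is long enough for (G2) to apply to the balls $\frac14O_j$. Stable arcs expand exponentially in backward time, so $k\le N$ if $K_0$ is large.

The image has bounded length and meets $\frac14O_{N-k}$. The map has bounded distortion if $n=1$, and is a homothety between horospheres otherwise. Hence some ball of radius $\nu R$ centred on $I$ is mapped into $\frac12O_{N-k}$. This ball misses $Z_+$. ∎

## Appendix B. Waves concentrated on a geodesic

The following construction is related to the logarithmic quasimodes of [7, 13].

**Lemma B.1.** *Let $x(\cdot)$ be a unit-speed geodesic and let $r_*>0$. There is $c_0>0$ such that, for small $h$ and $r_*\le r\le c_0\log(1/h)$, there exist $\lambda\asymp1/h$ and a unit vector $f$ with spectrum in $[\frac1{2h},\frac2h]$ and with the following properties.*

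- *$\|(\Lambda-\lambda)f\|\le C/r$.*
- *For every fixed smooth $b$ and $\varepsilon>0$, one has $bU(t)f=O(h^\infty)$, uniformly over those $|t|\le c_0\log(1/h)$ for which $x([t-r,t+r])$ stays at distance at least $\varepsilon$ from $\operatorname{supp}b$.*

*Proof.* Let $\phi_h$ be a normalized coherent state at $(x(0),\dot x(0))$, cut off spectrally to $[\frac1{2h},\frac2h]$. Egorov's theorem holds up to a small multiple of $\log(1/h)$; see [6] and [12, §2.2]. It gives $bU(t)\phi_h=O(h^\infty)$ whenever $|t|\le2c_0\log(1/h)$ and $\operatorname{dist}(x(t),\operatorname{supp}b)\ge\varepsilon$.

Fix a nonzero $\chi\in C_c^\infty((-1,1))$, and put
$$f_\lambda=\int\chi(t/r)\,e^{i\lambda t}U(t)\phi_h\,dt.$$
Plancherel's formula gives
$$\int\|f_\lambda\|^2d\lambda=cr,\qquad\int\|(\Lambda-\lambda)f_\lambda\|^2d\lambda=c'/r.$$
So the $\lambda$ with $\|(\Lambda-\lambda)f_\lambda\|\le Cr^{-1}\|f_\lambda\|$ carry at least half of the first integral. Those with $f_\lambda\ne0$ lie in $[\frac1{4h},\frac4h]$, so one of them has $\|f_\lambda\|^2\ge ch$. Take $f=f_\lambda/\|f_\lambda\|$. ∎

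## References

[1] N. Anantharaman, S. Nonnenmacher, *Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold*, Ann. Inst. Fourier 57 (2007).

[2] V. Bacot, M. Labousse, A. Eddi, M. Fink, E. Fort, *Time reversal and holography with spacetime transformations*, Nature Physics 12 (2016).

[3] C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992).

[5] J. Bourgain, S. Dyatlov, *Spectral gaps without the pressure condition*, Ann. of Math. 187 (2018).

[6] A. Bouzouina, D. Robert, *Uniform semiclassical estimates for the propagation of quantum observables*, Duke Math. J. 111 (2002).

[7] S. Brooks, *Logarithmic-scale quasimodes that do not equidistribute*, Int. Math. Res. Not. (2015).

[8] Y. Chitour, G. Mazanti, M. Sigalotti, *Persistently damped transport on a network of circles*, arXiv:1406.0731.

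[9] A. Cohen, *Fractal uncertainty in higher dimensions*, Ann. of Math. 202 (2025).

[10] R. J. Duffin, *A minimax theory for overdamped networks*, J. Rational Mech. Anal. 4 (1955).

[11] S. Dyatlov, L. Jin, *Semiclassical measures on hyperbolic surfaces have full support*, Acta Math. 220 (2018).

[12] S. Dyatlov, L. Jin, S. Nonnenmacher, *Control of eigenfunctions on surfaces of variable curvature*, J. Amer. Math. Soc. 35 (2022).

[13] S. Eswarathasan, S. Nonnenmacher, *Strong scarring of logarithmic quasimodes*, Ann. Inst. Fourier 67 (2017).

[14] M. Ghisi, M. Gobbino, *Resonance effects for linear wave equations with scale invariant oscillating damping*, arXiv:2312.15531.

[16] F. Hante, M. Sigalotti, M. Tucsnak, *On conditions for asymptotic stability of dissipative infinite-dimensional systems with intermittent damping*, J. Differential Equations 252 (2012).

[17] A. Haraux, P. Martinez, J. Vancostenoble, *Asymptotic stability for intermittently controlled second-order evolution equations*, SIAM J. Control Optim. 43 (2005).

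[18] L. Jin, *Damped wave equations on compact hyperbolic surfaces*, Comm. Math. Phys. 373 (2020).

[19] E. Kim, N. Miller, *Semiclassical measures on hyperbolic manifolds*, arXiv:2503.01528.

[20] P. Kleinhenz, *Sharp conditions for exponential and non-exponential uniform stabilization of the time-dependent damped wave equation*, arXiv:2309.15005.

[21] W. Klingenberg, *Riemannian manifolds with geodesic flow of Anosov type*, Ann. of Math. 99 (1974).

[22] J. Le Rousseau, G. Lebeau, P. Terpolilli, E. Trélat, *Geometric control condition for the wave equation with a time-dependent observation domain*, Anal. PDE 10 (2017).

[23] S. Nonnenmacher, M. Zworski, *Quantum decay rates in chaotic scattering*, Acta Math. 203 (2009).

[24] J. Plante, *Anosov flows*, Amer. J. Math. 94 (1972).

[26] C. D. Sogge, *Fourier Integrals in Classical Analysis*, Cambridge University Press, 1993.

[27] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
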